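# On spatially compact spacetimes: From non-proper actions to the de Sitter group via horizons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the isometry group of a globally hyperbolic Lorentz $n$-manifold with a compact Cauchy hypersurface. Namely, up to finite index and a compact kernel, it is a closed subgroup of $O(1,n)$, the isometry group of de Sitter space. The group may be discrete, and the metric need not be complete or analytic.

## 1 Introduction

Call a *spatially compact spacetime* a smooth, connected, time-oriented, globally hyperbolic Lorentz manifold with a compact Cauchy hypersurface. In dimension two, the lightlike geodesics of either family form a circle, and one has the following result.

**Theorem 1.1** [Mo] *If the isometry group of a spatially compact surface acts non-properly, then (up to finite index) its action on this circle is semi-conjugate to that of a subgroup of a finite cover of $PSL(2,\mathbb R)$.*

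In higher dimension, the results we know of need a further hypothesis.

- García-Heveling and Zeghib [GZ] assume that there are no observer horizons. They prove that the action is then proper, and that the group is built from a compact group and time translations.
- Kowalsky [Ko] and the authors of [ADZ, DMZ] allow any Lorentz manifold, but the group must be connected and semi-simple.
- Frances [Fr] allows discrete groups, and shows that groups of exponential growth are essentially subgroups of $PO(1,d)$. The manifold itself must be compact, which excludes global hyperbolicity.

We treat all spatially compact spacetimes, in every dimension. A continuous homomorphism is *proper* if it has compact kernel and closed image.

**Theorem 1.2** *Let $M$ be a spatially compact spacetime of dimension $n\ge2$. Then an open subgroup of finite index of $\mathrm{Iso}(M)$ has a proper homomorphism to $O(1,n)$.*

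Standard properties of $O(1,n)$ then give:

**Corollary 1.3** *Up to finite index and a finite kernel, every discrete subgroup of $\mathrm{Iso}(M)$ is a Kleinian group. Every closed subgroup with property (T) is compact. Every non-zero semi-simple subalgebra without compact factor of its Lie algebra is some $\mathfrak{so}(1,d)$, $d\le n$.*

**Remarks 1.4**

1) De Sitter space $dS_n$ shows that $O(1,n)$ is optimal. Compact kernels occur for its products with compact Riemannian manifolds.

2) Discrete groups do occur. Let $\Gamma$ be a torsion-free Kleinian group with non-empty domain of discontinuity. Choose $x\in dS_n$ whose future meets the sphere at infinity in a small ball with disjoint translates. Then $dS_n\setminus J^+(\Gamma x)$ is spatially compact. Its isometry group contains $\Gamma$, and is discrete if $\Gamma x$ spans $\mathbb R^{1,n}$.

3) The theorem concerns the group only. The metric can be perturbed wherever the action is proper, so no global warped product structure is to be expected.

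### 1.1 Non-properness versus horizons

The method comes from Arouche, Deffaf and Zeghib [ADZ], who build on [Ko, Ze]. Non-properness forces the components of certain weights of an equivariant tensor to vanish, and it produces lightlike geodesic hypersurfaces. These either lead to an action on a 1-manifold or force a large isotropy. We apply this scheme to the curvature tensor and to the images of a Cauchy hypersurface, so that no Killing field is needed.

#### 1.1.1 Recalls

Fix a smooth spacelike Cauchy hypersurface $\Sigma$ [BS]. It is compact and connected, and each inextendible causal curve meets it exactly once. A timelike flow identifies $M$ with $\mathbb R\times\Sigma$, and an achronal set meets each flow line at most once.

We write $g_k\to\infty$ if $(g_k)$ leaves every compact set of $\mathrm{Iso}(M)$. This group acts properly on the frame bundle, that is:

**Fact 1.5** *If $(g_k)$ maps a relatively compact sequence of frames to a relatively compact sequence of frames, then it has a convergent subsequence.*

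Let $\xi,\eta$ be future lightlike vectors with $\langle\xi,\eta\rangle=-1$. Give weight $1$ to $\xi$, weight $-1$ to $\eta$, and weight $0$ to the vectors orthogonal to both. A covariant tensor is **aligned** with $\xi$ if it vanishes on every tuple of such vectors of positive total weight. This depends only on $\mathbb R\xi$; it is the "type II" condition of [MCPP]. For the curvature we write $R(X,Y,Z,W)=\langle R(X,Y)Z,W\rangle$.

A **horizon** is a closed, connected, achronal, lightlike, totally geodesic embedded hypersurface $H$, along which $R$ and $\nabla R$ are aligned with the normal. Two distinct horizons **cross** if they meet. Let $\mathcal H$ be the set of horizons, and $O(H)$ the set of those crossing $H$.

We will see in §2.1 that $\mathcal H$ is compact. We will also see that each horizon has a **normalized** normal field, canonical up to a positive constant, and a class $[H]\in H^1(M,\mathbb Z)$, which takes finitely many values.

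From now on, $G$ is the subgroup of $\mathrm{Iso}(M)$ preserving the time orientation and each of these classes. It is open and of finite index.

#### 1.1.2 Attracting and repelling horizons

**Theorem 1.6** *Either $G$ has a proper homomorphism to $\mathbb R$, or there are minimal closed invariant sets $\Lambda_1,\Lambda_2\subset\mathcal H$ (possibly equal) such that, for $\{i,j\}=\{1,2\}$:*

*(i) The horizons of $\Lambda_1$ have a common class $\alpha$, and those of $\Lambda_2$ have class $-\alpha$.*

*(ii) For $H\in\Lambda_i$ and $H'\in\Lambda_j$, there is a sequence $(g_k)$ in $G$ with $g_kK\to H'$, uniformly for $K$ in compact subsets of $O(H)$.*

*(iii) If $K$ crosses $H\in\Lambda_i$, the scalar product of their normalized fields is constant on $K\cap H$.*

### 1.2 From horizons to the de Sitter group

In the second alternative there are three cases.

**Theorem 1.7** *The stabilizer in $G$ of a horizon has a proper homomorphism to $O(1,n)$, whose image preserves a lightlike line.*

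**Theorem 1.8** *If $G$ has no finite orbit in $\mathcal H$ and $\alpha=0$, then an open subgroup of finite index of $G$ has a proper homomorphism to $O(1,n)$.*

**Theorem 1.9** *If $G$ has no finite orbit in $\mathcal H$ and $\alpha\ne0$, then $G$ has a proper homomorphism to $PSL(2,\mathbb R)$.*

Since $\mathbb R$ and $PSL(2,\mathbb R)$ are closed subgroups of $O(1,2)$, Theorems 1.6–1.9 imply Theorem 1.2. Note that in the last two cases, $\Lambda_1$ and $\Lambda_2$ are infinite and minimal, hence have no isolated point.

## 2 Proof of Theorem 1.6

### 2.1 The space of horizons

A horizon $H$ is closed and totally geodesic, so it contains every geodesic tangent to it. Its lightlike geodesics, the *generators*, are thus inextendible. Hence $S_H=H\cap\Sigma$ is a compact connected hypersurface of $\Sigma$, which we identify with the space of generators.

Two horizons tangent at a point are equal. Crossing horizons are therefore transverse. A generator of $H$ meets a horizon $K\neq H$ at most once, since it then enters $I^+(K)$, which is disjoint from $K$.

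**Lemma 2.1** *$\mathcal H$ is compact and metrizable for Hausdorff convergence on compact sets. This convergence is smooth, with multiplicity one. In particular, crossing is an open condition.*

*Proof.* Suppose $H_k$ converges to a closed set $Z$, and let $x_k\in H_k$ tend to $x$. Along a subsequence, $T_{x_k}H_k$ tends to a lightlike hyperplane $\Pi$. The discs $\exp_{x_k}(T_{x_k}H_k)$ of a small fixed radius lie in $H_k$ and converge smoothly to the disc $\exp_x(\Pi)$.

These discs are graphs over a common open set of $\Sigma$. By achronality, $H_k$ has no other point above that set. So $Z$ coincides near $x$ with the limit disc, and has all the properties of a horizon, except possibly connectedness. Finally, $Z\cap\Sigma=\lim S_{H_k}$ is non-empty and connected, and it meets all generators. ◇

Intersection with $H$, cooriented towards the future, defines the class $[H]$. It is locally constant on $\mathcal H$, so it takes finitely many values.

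Let $\xi$ be a future normal field of $H$ with $\nabla_\xi\xi=0$. For $X$ tangent to $H$, we have
$$\nabla_X\xi=\omega(X)\,\xi$$
for some 1-form $\omega$. The metric of $H$ is thus pulled back from $S_H$. So is $\omega$, because $\omega(\xi)=0$ and $d\omega(\xi,X)\,\xi=R(\xi,X)\xi=0$ by alignment.

Replacing $\xi$ by $e^f\xi$, with $f$ a function on $S_H$, adds $df$ to $\omega$. As in [ABL], we call $\xi$ *normalized* if $\omega$ is coclosed on $S_H$. By Hodge theory, such a field exists, is unique up to a positive constant, and can locally be chosen to depend continuously on $H$. Isometries in $G$ send normalized fields to normalized fields.

### 2.2 Limits of Cauchy hypersurfaces

**Lemma 2.2** *Let $g_k\to\infty$ in $G$, and suppose that $\Sigma_k=g_k^{-1}\Sigma$ converges to a non-empty closed set $Z$. Then the convergence is smooth, with multiplicity one, and each component of $Z$ is a horizon.*

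*Proof.* Let $x_k\in\Sigma_k$ tend to $x\in Z$. We may assume that $y_k=g_kx_k\in\Sigma$ converges. By the Cartan decomposition of $O(1,n-1)$ and Fact 1.5, there are, after extraction, convergent frames $(\xi_k,\eta_k,e_k^i)$ at $x_k$ and $(\xi'_k,\eta'_k,e'^i_k)$ at $y_k$ with
$$Dg_k\,\xi_k=\lambda_k^{-1}\eta'_k,\qquad Dg_k\,\eta_k=\lambda_k\xi'_k,\qquad Dg_k\,e^i_k=e'^i_k,\qquad\lambda_k\to\infty .$$

Use the normal coordinates $\exp(u\eta+v\xi+\sum z_ie^i)$ at both points. Then $g_k$ reads $(u',v',z')=(v/\lambda_k,\lambda_ku,z)$. Near $y_k$, the spacelike hypersurface $\Sigma$ is a graph $v'=F_k(u',z')$ over a fixed box, with $F_k$ bounded in $C^\infty$. So $\Sigma_k$ contains the graph
$$u=\lambda_k^{-1}F_k(v/\lambda_k,z),$$
which converges smoothly to $\exp_x(\xi^\perp)$, where $\xi=\lim\xi_k$. As in Lemma 2.1, achronality shows that $Z$ coincides near $x$ with this disc. Hence $Z$ is a closed, achronal, lightlike, totally geodesic hypersurface.

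Evaluate $R$ or $\nabla R$ at $x_k$ on frame vectors of total weight $w>0$. By invariance, the result is $\lambda_k^{-w}$ times a component of the same tensor at $y_k$. It therefore tends to $0$, which proves alignment. ◇

### 2.3 The proper case

Suppose that $\{g\in G: g\Sigma\cap D\ne\emptyset\}$ is compact for every compact $D\subset M$. We construct a proper homomorphism to $\mathbb R$. We may assume that $G$ is not compact. Then the open set $G^+=\{f\in G: f\Sigma\subset I^+(\Sigma)\}$ contains some element $\tau$.

If $f$ lies in the symmetric difference of $G^+$ and $gG^+$, then $f\Sigma$ meets the compact region between $\Sigma$ and $g\Sigma$. So, for a left Haar measure,
$$t(g)=\int_G(1_{G^+}-1_{gG^+})$$
is a well defined, locally bounded homomorphism. It is therefore continuous.

We have $\tau^2G^+\subset G^+$, and the difference contains a neighborhood of $\tau$. Thus $t(\tau)>0$, and $\tau^{\pm k}\to\infty$. By hypothesis, $\tau^{\pm k}\Sigma$ then leaves every compact set, so the $\tau$-translates of $J^+(\Sigma)\cap J^-(\tau\Sigma)$ cover $M$. Using the hypothesis again, $\langle\tau\rangle$ is cocompact in $G$. Hence $t$ is proper.

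### 2.4 End of the proof

Otherwise, there is a sequence $g_k\to\infty$ such that $\Sigma_k=g_k^{-1}\Sigma$ has a non-empty limit $Z$. By Lemma 2.2, $\Sigma\cap\Sigma_k$ converges smoothly to the non-empty manifold $\Sigma\cap Z$. The lemma then also applies to $g_k^{-1}$, and $g_k(\Sigma\cap\Sigma_k)=g_k\Sigma\cap\Sigma$.

After extraction, we find components $N_k$ of $\Sigma\cap\Sigma_k$ and horizons $H^\pm$ such that $N_k\to S_{H^-}$ and $g_kN_k\to S_{H^+}$ smoothly.

• Choose future lightlike normal fields $\xi_k,\eta_k$ along $N_k$, with $\langle\xi_k,\eta_k\rangle=-1$ and coclosed connection form, such that $\xi_k$ tends to a normalized field $\xi$ of $H^-$. Choose likewise $\xi_k',\eta_k'$ along $g_kN_k$, with $\xi'_k$ tending to a normalized field $\xi'$ of $H^+$.

By uniqueness of the normalization, $Dg_k$ sends the first pair to the second, up to order and constant factors. The normal of $\Sigma_k$ tends to the direction of $\xi$, and that of $g_k\Sigma$ tends to the direction of $\xi'$. This forces
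$$Dg_k\,\xi_k=\lambda_k^{-1}\eta'_k,\qquad Dg_k\,\eta_k=\lambda_k\xi'_k, \tag{1}$$
where $\lambda_k\to\infty$ is now *constant* along $N_k$.

• The spacelike normal vectors of $N_k$ form two open cones, which contain $\eta_k-\xi_k$ and $\xi_k-\eta_k$ respectively. In $\Sigma$, the class of $N_k$, cooriented by the first cone, is $[H^-]$. The same holds in $\Sigma_k$, because the timelike projection $\Sigma_k\to\Sigma$ fixes $N_k$ and respects the cones. By (1), $g_k$ sends the first cone to the cone of $\xi_k'-\eta_k'$. As $G$ fixes the classes, $[H^+]=-[H^-]$.

• Let $K_k\to K$, where $K$ crosses $H^-$ at $x=\exp_p(v\xi)$, $p\in S_{H^-}$. By transversality, $K_k$ contains a point $x_k=\exp_{p_k}(v_k\xi_k)$ with $p_k\in N_k$, $p_k\to p$ and $v_k\to v$. Then
$$g_kx_k=\exp_{g_kp_k}(v_k\lambda_k^{-1}\eta'_k)$$
subconverges to a point $q\in S_{H^+}$.

Let $\zeta_k\to\zeta$ be normalized fields of $K_k$ and $K$. Transporting (1) parallelly from $p_k$ to $x_k$, we get
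$$\lambda_k^{-1}Dg_k\,\zeta_k(x_k)\longrightarrow-\langle\zeta,\xi\rangle_x\;\xi'(q).$$
So every limit of $g_kK_k$ is tangent to $H^+$, and thus $g_kK_k\to H^+$. Moreover, the fields $\lambda_k^{-1}g_{k*}\zeta_k$ are normalized, so they converge to $-\langle\zeta,\xi\rangle_x\,\xi'$ everywhere. Hence $\langle\zeta,\xi\rangle_x$ does not depend on $x\in K\cap H^-$.

• We have proved (i)–(iii) for the pair $(H^-,H^+)$. The sequence $g_k^{-1}$ proves them for $(H^+,H^-)$. These properties are invariant under $G\times G$. They also pass to limits of pairs: crossing is open, so a compact subset of $O(H)$ lies in $O(H_1)$ for all $H_1$ close to $H$. It remains to choose minimal sets $\Lambda_1\subset\overline{GH^-}$ and $\Lambda_2\subset\overline{GH^+}$. ◇

## 3 Proof of Theorem 1.7

Let $H$ be a horizon, $S=S_H$, and $\xi$ a normalized field. The affine parameter $v$, with $\xi=\partial_v$ and $v=0$ on $S$, identifies $H$ with an open subset of $S\times\mathbb R$. An element $g$ of the stabilizer acts by
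$$g(s,v)=(\sigma s,\ \lambda v+\varphi(\sigma s)),$$
where $\sigma\in\mathrm{Iso}(S)$, $\lambda>0$ and $\varphi\in C^\infty(S)$. It acts on graphs by $g\cdot f=\lambda f\circ\sigma^{-1}+\varphi$. This is a similarity of ratio $\lambda$ for the $L^2$ norm. We look for a finite-dimensional invariant affine subspace.

• Extend vector fields $X,Y$ of $S$ to $S\times\mathbb R$ in the obvious way, and write $\nabla_XY=\nabla^S_XY+a(X,Y)\xi$. By alignment, $R(\xi,X)Y=r(X,Y)\xi$ for some tensor $r$, and $(\nabla_\xi R)(\xi,X)Y=0$. The latter gives $\partial_vr=0$. The definition of the curvature gives $\partial_va=\nabla^S\omega+\omega\otimes\omega+r$. So $a=a_0+va_1$ is affine in $v$.

The second fundamental form of the graph of $f$ in $H$ is therefore $\chi(f)\,\xi$, where
$$\chi(f)=a_0+Lf,\qquad Lf=\mathrm{Hess}\,f+\omega\otimes df+df\otimes\omega+fa_1 .$$
For small $f$, naturality gives $\chi(g\cdot f)=\lambda\,\sigma_*\chi(f)$. Both sides are affine, so this holds for all $f$.

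• The symbol of $L$ is injective, so $L^*L$ is elliptic. The functions minimizing $\|\chi(f)\|_{L^2}$ thus form a non-empty affine space $\mathcal A\subset C^\infty(S)$, parallel to $\ker L$. It is invariant. An element of $\ker L$ is determined by its 1-jet at a point, so $m=\dim\mathcal A\le n-1$. Together with $\lambda$, the action on $\mathcal A$ defines a continuous homomorphism
$$\rho:\mathrm{Stab}_G(H)\to(\mathbb R^*_+\times O(m))\ltimes\mathbb R^m\subset O(1,m+1).$$

• Suppose that $\rho(g_k)$ is bounded, and fix $f_0\in\mathcal A$. Then $\log\lambda_k$ is bounded, and $\varphi_k=g_k\cdot f_0-\lambda_kf_0\circ\sigma_k^{-1}$ is bounded in $C^\infty$. So a subsequence of $g_k$ converges to a diffeomorphism $g_\infty$ of $S\times\mathbb R$.

The open set $g_\infty(H)$ lies in the closure of $H$, so $g_\infty(p)\in H$ for some $p\in H$. A linear isometry is continuously determined by its restriction to a lightlike hyperplane. Hence $D_pg_k$ converges. By Fact 1.5, $\rho$ is proper. ◇

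## 4 Proof of Theorem 1.8

### 4.1 An algebraic lemma

Given $\xi,\eta$ as in §1.1.1, and $X,Y$ orthogonal to both, put
$$b(X,Y)=R(\eta,X,Y,\xi),\qquad\kappa=-R(\xi,\eta,\eta,\xi).$$
For $a$ orthogonal to $\xi$ and $\eta$, let $A_a$ be the skew endomorphism with $A_a\xi=a$, $A_a\eta=0$ and $A_aX=\langle X,a\rangle\eta$.

**Lemma 4.1** *Let $a\neq0$, and suppose that $R$, $\nabla R$, $A_a\cdot R$ and $A_a\cdot\nabla R$ are aligned with $\xi$. Then $b$ is symmetric, $b(a,\cdot)=-\kappa\langle a,\cdot\rangle$, and $(\nabla_aR)(\xi,\eta,\eta,\xi)=0$.*

*Proof.* Let $T_0$ be the weight zero part of $T=R$ or $\nabla R$. Since $A_a$ lowers weights by one, the hypothesis gives $A_a\cdot T_0=0$. Let $E=\mathrm{span}(\xi,\eta,a)$. Then $T_0$ is annihilated by a Borel subalgebra of $\mathfrak{so}(E)\simeq\mathfrak{sl}(2,\mathbb R)$, hence by all of $\mathfrak{so}(E)$.

Thus $R_0$ has constant curvature $\kappa$ on $E$. Its components with exactly three arguments in $E$ are multiples of the volume form of $E$, so they vanish by the Bianchi identity. There is no invariant 2-form on $E$, so $R_0(E^\perp,E^\perp,E,E)=0$. By the Bianchi identity, $b$ is then symmetric on $E^\perp$. The claims on $b$ follow.

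Finally, the restriction of $(\nabla R)_0$ to $E$ lies in $E\otimes S^2\Lambda^2E\simeq E\otimes S^2E$, which has no non-zero invariant. ◇

### 4.2 Infinitesimal deformations of a horizon

Fix $H\in\Lambda_1$, a normalized field $\xi$, and $S=S_H$. Let $\eta$ be a lightlike field along $H$ with $\langle\xi,\eta\rangle=-1$, orthogonal to $S$ on $S$. Over a compact neighborhood $W=\{|v|\le\delta\}$ of $S$ in $H$, a horizon $K$ close to $H$ is a graph $\{\exp(u_K\eta)\}$.

Total geodesy of a graph is an equation $\partial^2u=F(p,u,\partial u)$ with $F$ smooth. Being lightlike, and the alignment conditions, are smooth equations of order one.

Let $K_j\ne K_j'$ in $\Lambda_1$ tend to $H$, and let $\varepsilon_j$ be the $C^1$ norm of $u_{K'_j}-u_{K_j}$. Subtracting the two second order equations shows that $(u_{K'_j}-u_{K_j})/\varepsilon_j$ is bounded in $C^\infty$. A subsequence converges to a function $J\neq0$, which solves the linearized equations.

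To write these equations, let $\dot\xi$ be the derivative of the normal under the variation $J\eta$, and let $X,Y$ be tangent to $H$. Differentiating $\langle\xi,Y\rangle=0$ gives
$$\langle\dot\xi,Y\rangle=DJ(Y),\qquad\text{where } DJ=dJ-J\omega .$$
Differentiating $\langle\xi,\xi\rangle=0$ then gives $\xi J=0$. So $J$ is a function on $S$, and we view $DJ$ also as a vector field on $S$. Differentiating $\langle\nabla_X\xi,Y\rangle=0$, and the alignment conditions, gives along $S$:
$$(\nabla_XDJ)(Y)-\omega(X)DJ(Y)=J\,b(X,Y), \tag{2}$$
$$J\,\nabla_\eta T-A_{DJ}\cdot T\ \text{ is aligned, for } T=R,\ \nabla R. \tag{3}$$

Let $\mathcal J$ be the vector space spanned by all these limits $J$. It is non-zero, since $H$ is not isolated. Its elements satisfy (2) and (3), which are linear.

By (2), an element of $\mathcal J$ is determined by its 1-jet at a point. So $\dim\mathcal J\le n-1$, and at a zero $s$ of $J\ne0$ we have $DJ(s)\ne0$. By (3), Lemma 4.1 applies at $s$ with $a=DJ(s)$.

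The first integral in the next proof is similar to that of He, Petersen and Wylie [HPW].

**Lemma 4.2** *Either $\mathcal J$ is spanned by a function without zero, or there is a positive definite quadratic form $Q$ on $\mathcal J$ such that every $J\neq0$ has a zero $s$ with $Q(J)=|DJ(s)|^2$.*

*Proof.* This is clear if $\dim\mathcal J=1$. Assume $\dim\mathcal J\ge2$.

• Every $J$ has a zero. Otherwise, take $J'$ independent of $J$, and let $c$ be the maximum of $J'/J$. Then $J'-cJ$ has a vanishing 1-jet at some point, which is impossible.

• At every $s\in S$ some non-zero $J_s\in\mathcal J$ vanishes, so $b$ is symmetric everywhere. The antisymmetric part of (2) gives $d\omega=0$. Locally, we may thus rescale $\xi$ so that $\omega=0$, that is $D=d$. Put
$$Q(J,J')=\langle DJ,DJ'\rangle+\kappa JJ' .$$

Work on the dense open set where some element of $\mathcal J$ does not vanish. By Lemma 4.1, the linear map $J\mapsto b(DJ,\cdot)+\kappa\,dJ$ vanishes at $s$ whenever $J(s)=0$. It therefore equals $J\theta_0$ for a smooth 1-form $\theta_0$. By (2),
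$$dQ(J,J')=JJ'\,\theta,\qquad\theta=2\theta_0+d\kappa .$$

Apply $d$, with $J=J_s$ and $J'(s)\ne0$. We find $\theta\wedge dJ_s=0$ at $s$, so $\theta$ is proportional there to $\langle a,\cdot\rangle$, where $a=DJ_s(s)$. By Lemma 4.1, $\theta_0(a)=0$. Also $d\kappa(a)=-(\nabla_aR)(\xi,\eta,\eta,\xi)=0$, since the terms involving derivatives of the frame cancel or vanish by alignment. Hence $\theta=0$.

• For the normalized field $\xi$, this means that $Q(J)=|DJ|^2+\kappa J^2$ satisfies $dQ(J)=2Q(J)\,\omega$. For $J\neq0$ it is positive at a zero of $J$, hence everywhere. So $\omega$ is exact. Being coclosed, it vanishes, and $Q(J)$ is a constant. ◇

### 4.3 Nearby horizons cross

Since $\alpha=0$, each $K\in\Lambda_1$ separates $M$ into a past side $P_K$ and a future side $F_K$. No future causal curve leaves $F_K$, and no past causal curve leaves $P_K$.

**Lemma 4.3** *The first alternative of Lemma 4.2 does not occur.*

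*Proof.* Suppose it does. Then, for $K\neq K'$ in a small neighborhood $U$ of $H$ in $\Lambda_1$, the function $u_{K'}-u_K$ has no zero. Say it is positive, so that $S_{K'}\subset F_K$ and $S_K\subset P_{K'}$.

Following generators, we get $K'\cap J^+(\Sigma)\subset F_K$ and $K\cap J^-(\Sigma)\subset P_{K'}$. So $K$ and $K'$ are disjoint, and $K\cup P_K\subset P_{K'}$. Write $K\prec K'$ for this last relation, which is $G$-invariant.

The function $K\mapsto\mathrm{vol}(P_K\cap\Sigma)$ is continuous, and strictly increasing for $\prec$. The set $U$ is infinite and totally ordered. So the set of $K\in\Lambda_1$ such that $K\prec K'$ for some $K'\in\Lambda_1$ has non-empty interior. By minimality it is all of $\Lambda_1$. This is absurd at a maximum of the volume. ◇

For normalized fields $\zeta,\zeta'$ of crossing horizons of $\Lambda_1$, let $\beta(\zeta,\zeta')=-\langle\zeta,\zeta'\rangle$. This is a positive constant, by Theorem 1.6(iii). Set $\beta=0$ for two fields of the same horizon. Let $w(K)\in\mathcal J$ be the $L^2$-orthogonal projection of $u_K|_S$.

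**Lemma 4.4** *Two distinct horizons $K,K'\in\Lambda_1$ close enough to $H$ cross. As they tend to $H$, and their normalized fields $\zeta,\zeta'$ tend to $\xi$,*
$$\beta(\zeta,\zeta')=\big(\tfrac12+o(1)\big)\,Q\big(w(K')-w(K)\big).$$

*Proof.* It suffices to consider sequences $K_j,K'_j$ giving a limit $J$ as in §4.2. Let $s$ be the zero of $J$ given by Lemma 4.2. As $J$ changes sign at $s$, the graphs meet above points $s_j\to s$. There, the two normal directions differ by $\varepsilon_j(DJ(s)+o(1))$.

For lightlike vectors, $-\langle\zeta,\zeta'\rangle=\frac12\langle\zeta-\zeta',\zeta-\zeta'\rangle$. Hence $\beta=\frac12\varepsilon_j^2(Q(J)+o(1))$. On the other hand, $w(K'_j)-w(K_j)=\varepsilon_j(J+o(1))$. ◇

### 4.4 End of the proof

• By Lemma 4.4, some $K\in\Lambda_1$ crosses $H$. By Theorem 1.6(ii), $\Lambda_2\subset\overline{GK}$. So $\Lambda_1=\Lambda_2$.

The relation "equal or crossing" is transitive on $\Lambda_1$. Indeed, two distinct horizons crossing a third one can be moved simultaneously close to $H$, where they cross. The classes are open, by Lemma 4.4 applied at each point of $\Lambda_1$, so they are finite in number. Let $\Lambda$ be one of them. Its stabilizer $G_0$ is open and of finite index. Let $\mathcal C$ be the cone of normalized fields of the horizons of $\Lambda$. Then $\beta$ is a continuous $G_0$-invariant function on $\mathcal C\times\mathcal C$.

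• Take $\zeta_1,\dots,\zeta_m\in\mathcal C$ on distinct horizons $K_1,\dots,K_m$. They all cross any further horizon of $\Lambda$, so there are $g_k\in G$ with $g_kK_i\to H$ for all $i$. Write $g_{k*}\zeta_i=c_{ik}\zeta_{ik}$ with $\zeta_{ik}\to\xi$, and put $w_{ik}=w(g_kK_i)$. By invariance and Lemma 4.4,
$$\beta(\zeta_i,\zeta_j)=\lim_k\tfrac12c_{ik}c_{jk}\,Q(w_{ik}-w_{jk}).$$

The matrix on the right is minus the Gram matrix of the lightlike vectors $c_{ik}(1,w_{ik},\frac12Q(w_{ik}))$. These lie in the Minkowski space $\mathbb R\times\mathcal J\times\mathbb R$, with quadratic form $Q(w)-2pq$ at $(p,w,q)$. So every matrix $(-\beta(\zeta_i,\zeta_j))$ has rank at most $n+1$ and at most one negative eigenvalue.

• We now use the standard construction attached to such a kernel (see [MP]). Extend $-\beta$ bilinearly to the vector space with basis $\mathcal C$, and divide by the kernel. This gives a Lorentz vector space $V$ of dimension at most $n+1$, a representation $\rho:G_0\to O(V)\subset O(1,n)$, and an equivariant map $\iota:\mathcal C\to V$.

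The map $\iota$ is continuous and homogeneous. It sends distinct horizons to distinct lightlike rays, because $\beta>0$ on them. As $\Lambda$ is compact, $\iota$ is a homeomorphism onto its image. In particular $\rho$ is continuous.

• Suppose that $\rho$ is not proper, so that $\rho(g_k)$ converges for some $g_k\to\infty$. Replacing this sequence by $g_j^{-1}g_{k(j)}$, with $k(j)$ large, we may assume that $\rho(g_k)\to1$. Then $g_{k*}\zeta\to\zeta$ for all $\zeta\in\mathcal C$.

Take $K\ne K'$ in $\Lambda$, with normalized fields $\zeta,\zeta'$. The Riemannian manifold $N=K\cap K'$ may be non-compact. However, it embeds isometrically in $S_K$, so it has finite volume. Choose a compact domain $N_0\subset N$ with more than half of this volume.

By transversality, $g_kN=g_kK\cap g_kK'$ contains domains $N_k$ converging smoothly to $N_0$. For large $k$, both $N_k$ and $g_kN_0$ fill more than half of $g_kN$. So there is $x_k\in N_0$ with $g_kx_k\in N_k$.

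Consider the frame at $x_k$ formed by $\zeta$, $\zeta'$ and an orthonormal basis of $T_{x_k}N$. These frames, and their images by $g_k$, stay in compact sets. This contradicts Fact 1.5. ◇

## 5 Proof of Theorem 1.9

### 5.1 Two ordered sets

No two horizons of the same $\Lambda_i$ cross. Otherwise Theorem 1.6(ii) would give $\Lambda_1=\Lambda_2$, and hence $\alpha=-\alpha$.

The class $\alpha$ is primitive, being dual to a connected non-separating hypersurface. Let $\tilde M$ be the associated infinite cyclic cover, $z$ a generator of its deck group, and $\tilde\Sigma$ the preimage of $\Sigma$. Let $\tilde G$ be the group of all lifts of elements of $G$. It commutes with $z$.

Let $\tilde\Lambda_i$ be the set of lifts of horizons of $\Lambda_i$. Each such lift $H$ separates $\tilde M$ into a *right* side, which contains $zH$, and a *left* side. Of two disjoint lifts, one lies on the left of the other, which we write $H<K$. This relation is transitive and $\tilde G$-invariant, and it totally orders each $\tilde\Lambda_i$.

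The signed volume between $H\cap\tilde\Sigma$ and a fixed such hypersurface is a continuous, strictly increasing function of $H$. It embeds $\tilde\Lambda_i$ in $\mathbb R$ as a closed periodic set without isolated point. Collapsing the gaps, we get a monotone proper surjection $\pi_i:\tilde\Lambda_i\to\mathbb R$. It is equivariant for a minimal action of $\tilde G$ by increasing homeomorphisms. All its fibers are single points, except countably many which have two points.

**Lemma 5.1** *Some element of $\tilde\Lambda_1$ crosses some element of $\tilde\Lambda_2$.*

*Proof.* Otherwise $\tilde\Lambda_1\cup\tilde\Lambda_2$ is totally ordered, and embeds in $\mathbb R$ as the union of two disjoint closed periodic sets. Consider the elements of $\tilde\Lambda_1$ having an immediate successor in $\tilde\Lambda_2$. They form a non-empty invariant set which is finite modulo $z$. This gives a finite orbit in $\mathcal H$, a contradiction. ◇

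### 5.2 The circle

The commuting homeomorphism $h$ constructed here replaces the one that Monclair [Mo] obtains from the conformal boundary. Compare also with [Gh, §5].

• For $H\in\tilde\Lambda_1$, and $K$ ranging over $\tilde\Lambda_2$, set
$$e^-(H)=\sup\{\pi_2(K):K<H\},\qquad e^+(H)=\inf\{\pi_2(K):K>H\}.$$
Both sets are non-empty. Indeed, for large $j$, a generator of $H$ reaching $z^{j+1}K$ would first meet $z^jK$. Its projection to $M$ would then meet one horizon twice. So $H<z^{j+1}K$, and similarly on the left. It follows that $e^-\le e^+$ are finite.

The maps $e^\pm$ are non-decreasing and equivariant, so their images are dense. They therefore factor through $\pi_1$ as continuous non-decreasing surjections of $\mathbb R$. Such a map is constant on no interval, since by minimality it would be constant everywhere. So both are homeomorphisms.

Identify the two lines by $e^-$, and write $\pi$ for both projections. Then $e^+=h\circ\pi$, where $h\geq\mathrm{id}$ is a homeomorphism commuting with $\tilde G$. By definition, for $H\in\tilde\Lambda_1$ and $K\in\tilde\Lambda_2$:

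- $K<H$ if $\pi(K)<\pi(H)$;
- $K$ crosses $H$ if $\pi(H)<\pi(K)<h\pi(H)$;
- $K>H$ if $\pi(K)>h\pi(H)$.

Crossing is open, so Lemma 5.1 gives $h\ne\mathrm{id}$. By minimality, a homeomorphism which commutes with $\tilde G$ and has a fixed point is trivial. Hence $h>\mathrm{id}$ everywhere.

• Lifting Theorem 1.6(ii), we obtain:
$$\text{for all } x,y\in\mathbb R,\ \text{some sequence } g_k\in\tilde G \text{ tends to } y \text{ on } (x,hx). \tag{4}$$
Indeed, the image of a compact subinterval is connected and lies close to the $z$-orbit of $y$. So it lies close to $y$ for a suitable lift.

Choose $m$ such that $c=h^{-m}z$ satisfies $x\le cx<hx$. Suppose $cx>x$. Then $x'$ and $cx'$ both lie in $(x,hx)$, for $x'$ slightly larger than $x$. By (4), $cy=y$ for all $y$, which is a contradiction. So $cx=x$, and $c=\mathrm{id}$. Thus $z=h^m$, and $G$ acts continuously on the circle $C=\mathbb R/\langle h\rangle$.

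Since generators may be incomplete, the next lemma is not automatic.

**Lemma 5.2** *If $\pi(H)<\pi(K)<h\pi(H)$, then every generator of $K$ meets $H$.*

*Proof.* Choose $y$ such that $\pi_1^{-1}(y)$, $\pi_1^{-1}(h^{-1}y)$ and $\pi_2^{-1}(y)$ are single points $H_0$, $H_1$ and $K_0$. Then $K_0$ is a limit from both sides in $\tilde\Lambda_2$. As crossing is open, the three rules above give $H_1<K_0<H_0$.

Apply (4) with $x$ slightly smaller than $\pi(H)$. Then $g_kH\to H_0$ and $g_kK\to K_0$. For large $k$, the section $K\cap g_k^{-1}\tilde\Sigma$ thus lies on the left of $H$.

Apply (4) with $\pi(H)<x<\pi(K)$. Now $g_kH\to H_1$ and $g_kK\to K_0$, so the section lies on the right of $H$. Each generator of $K$ meets both sections, and hence meets $H$. ◇

### 5.3 End of the proof

We show that $G$ acts properly on triples of distinct points of $C$. Suppose that a sequence of triples and its image by $(g_k)$ both converge to triples of distinct points.

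Lift the triples to $a_k<b_k<c_k<ha_k$, and lift $g_k$ to $\tilde G$. We may assume that these points and their images converge in $\mathbb R$, and the inequalities remain strict in the limit. Choose $H_k,H'_k\in\tilde\Lambda_1$ above $a_k,b_k$, and $K_k\in\tilde\Lambda_2$ above $c_k$. Choose also a generator $\gamma_k$ of $K_k$. After extraction, these objects and their images by $g_k$ all converge.

By Lemma 5.2, the limit of $\gamma_k$ meets the limits of $H_k$ and $H'_k$. It does so transversally, at two distinct points. So the points $x_k=\gamma_k\cap H_k$ and $x'_k=\gamma_k\cap H'_k$ converge to distinct points. The same argument applies to $g_kx_k$ and $g_kx'_k$.

Let $\xi_k$ be the vector tangent to $\gamma_k$ at $x_k$ with $\exp\xi_k=x'_k$. Then $\xi_k$ and $Dg_k\xi_k$ have non-zero limits. Complete $\xi_k$ by the normal $\eta_k$ of $H_k$ with $\langle\xi_k,\eta_k\rangle=-1$, and by an orthonormal basis of $T_{x_k}(H_k\cap K_k)$. These frames and their images stay in compact sets. By Fact 1.5, $(g_k)$ has a convergent subsequence.

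Hence $G\to\mathrm{Homeo}^+(C)$ has compact kernel and closed image. Properness on triples also implies that the image is a *convergence group* [Bo, §1]. This means that every sequence in it has a subsequence which converges either uniformly to a homeomorphism, or to a constant, locally uniformly outside one point. We conclude with the convergence group theorem.

**Fact 5.3** ([Tu, Ga, CJ] for discrete groups, [Hi] otherwise) *A convergence group of orientation preserving homeomorphisms of the circle is topologically conjugate to a subgroup of $PSL(2,\mathbb R)$.*

This gives a proper homomorphism $G\to PSL(2,\mathbb R)$, and completes the proofs of Theorems 1.9 and 1.2. ◇

## References

[ABL] A. Ashtekar, C. Beetle, J. Lewandowski, Geometry of generic isolated horizons. *Class. Quantum Grav.* 19 (2002).

[ADZ] A. Arouche, M. Deffaf, A. Zeghib, On Lorentz dynamics: from group actions to warped products via homogeneous spaces. *Trans. Amer. Math. Soc.* 359 (2007).

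[Bo] B. Bowditch, Convergence groups and configuration spaces. In *Geometric Group Theory Down Under*, de Gruyter (1999).

[BS] A. Bernal, M. Sánchez, On smooth Cauchy hypersurfaces and Geroch's splitting theorem. *Comm. Math. Phys.* 243 (2003).

[CJ] A. Casson, D. Jungreis, Convergence groups and Seifert fibered 3-manifolds. *Invent. Math.* 118 (1994).

[DMZ] M. Deffaf, K. Melnick, A. Zeghib, Actions of noncompact semisimple groups on Lorentz manifolds. *Geom. Funct. Anal.* 18 (2008).

[Fr] C. Frances, Isometry group of Lorentz manifolds: a coarse perspective. *Geom. Funct. Anal.* 31 (2021).

[Ga] D. Gabai, Convergence groups are Fuchsian groups. *Ann. of Math.* 136 (1992).

[Gh] É. Ghys, Groups acting on the circle. *Enseign. Math.* 47 (2001).

[GZ] L. García-Heveling, A. Zeghib, Isometries of spacetimes without observer horizons. Preprint (2025).

[Hi] A. Hinkkanen, Abelian and nondiscrete convergence groups on the circle. *Trans. Amer. Math. Soc.* 318 (1990).

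[HPW] C. He, P. Petersen, W. Wylie, Warped product rigidity. *Asian J. Math.* 19 (2015).

[Ko] N. Kowalsky, Noncompact simple automorphism groups of Lorentz manifolds and other geometric manifolds. *Ann. of Math.* 144 (1996).

[MCPP] R. Milson, A. Coley, V. Pravda, A. Pravdová, Alignment and algebraically special tensors in Lorentzian geometry. *Int. J. Geom. Methods Mod. Phys.* 2 (2005).

[Mo] D. Monclair, Isometries of Lorentz surfaces and convergence groups. *Math. Ann.* 363 (2015).

[MP] N. Monod, P. Py, Self-representations of the Möbius group. *Ann. H. Lebesgue* 2 (2019).

[Tu] P. Tukia, Homeomorphic conjugates of Fuchsian groups. *J. Reine Angew. Math.* 391 (1988).

[Ze] A. Zeghib, Isometry groups and geodesic foliations of Lorentz manifolds, Part I. *Geom. Funct. Anal.* 9 (1999).
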